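\documentclass{amsart}
\usepackage{amssymb,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}

\begin{document}

\title{Classifying Lagrangian slice disks with mixed tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all Lagrangian fillings of a Legendrian knot with $\tb=-1$ in terms of curves on a genus one Seifert surface, provided that this surface caps off to a mixed torus. As applications, we show that a maximal Legendrian representative of $m(9_{46})$ has exactly two orientable exact fillings up to Hamiltonian isotopy, that infinitely many pretzel knots have exactly one, and that every positive integer is the number of fillings of some knot of genus one.
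\end{abstract}

\maketitle

\section{Introduction}

One of the basic problems of low-dimensional symplectic topology is to list the Lagrangian fillings of a given Legendrian knot. There are many ways to build fillings and to tell them apart, but very few ways to show that a list is complete. In this paper we produce complete lists for infinite families of Lagrangian slice knots, beginning with $m(9_{46})$. The method is to cut the exterior of an unknown Lagrangian disk along a solid torus foliated by holomorphic annuli.

By a \emph{Lagrangian filling} of a Legendrian knot $\Lambda\subset(S^3,\xi_{\mathrm{std}})$ we mean a properly embedded, orientable, exact Lagrangian surface in $\RR^4$ which agrees with the cone over $\Lambda$ outside a compact set. Fillings are counted up to compactly supported Hamiltonian isotopy, and $\DD(\Lambda)$ denotes the set of classes of fillings by disks. A filling of genus $g$ forces $\tb(\Lambda)=2g-1$ \cite{Cha}. So $\DD(\Lambda)$ is empty unless $\tb(\Lambda)=-1$, and in that case it contains every filling of $\Lambda$.

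Here is some of what is known about the number of fillings.
\begin{itemize}
\item (Eliashberg--Polterovich \cite{EP}) The unknot with $\tb=-1$ has exactly one filling.
\item (Thomson \cite{Tho}) The standard Legendrian Hopf link has exactly two.
\item (Ekholm--Honda--K\'alm\'an \cite{EHK}, Pan \cite{Pan}) The maximal $(2,n)$ torus link has at least a Catalan number of fillings. Casals \cite{Cas} conjectured that there are no others.
\item (Casals--Gao \cite{CG}) Most maximal positive torus links have infinitely many fillings.
\item (Cornwell--Ng--Sivek \cite{CNS}, Conway--Etnyre--Tosun \cite{CET}, Li--Tange \cite{LT}) Many knots bound Lagrangian disks, and some bound several. The standard example is $m(9_{46})$, which has at least two.
\end{itemize}
Only the first two results give upper bounds, and we have not found in the literature a nonempty classification for any nontrivial knot.

To state our main theorem we need the mixed tori of Christian and Menke \cite{CM}. A convex torus $T$ is \emph{mixed} if it lies between two basic slices whose union is virtually overtwisted. Such a torus comes with a finite set of \emph{splitting slopes}, recalled in Section~\ref{sec:split}.

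Now let $\tb(\Lambda)=-1$, and let $M_\Lambda$ be the result of contact $(+1)$-surgery on $\Lambda$. This is a topological $0$-surgery, so a genus one Seifert surface $F$ caps off to a torus in $M_\Lambda$. We want this torus to be mixed. Precisely, we call $F$ a \emph{mixed Seifert surface} if it shares a once-punctured torus with a nonseparating mixed torus $T\subset M_\Lambda$, and if this common subsurface contains, for each splitting slope $s$, a Legendrian curve $\gamma_s$ of slope $s$ which meets the dividing set of $T$ twice. Each $\gamma_s$ is a Legendrian knot in $S^3$, and $F$ induces on it the framing $\tb(\gamma_s)+1$.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be a Legendrian knot with $\tb(\Lambda)=-1$ which has a mixed Seifert surface. Then there is a surjection
\[
\bigsqcup_s\DD(\gamma_s)\longrightarrow\DD(\Lambda),
\]
where $s$ runs over the splitting slopes. In particular, $\Lambda$ bounds a Lagrangian disk if and only if one of the curves $\gamma_s$ does.
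\end{theorem}

\begin{remark}
A curve $\gamma_s$ can contribute only if $F$ induces the zero framing on it, that is, only if it is a \emph{derivative} of $\Lambda$. This happens for at most two slopes.
\end{remark}

Two earlier results lie behind Theorem~\ref{thm:main}. The first is the theorem of Christian and Menke \cite{CM} that an exact filling of a contact manifold splits along a solid torus bounded by any given mixed torus. It is the source of all our upper bounds. The second is the observation of Conway, Etnyre and Tosun \cite{CET} that exteriors of Lagrangian disks are the exact fillings of contact $(+1)$-surgeries. We need a version of it which keeps track of Hamiltonian isotopy classes.

The last sentence of Theorem~\ref{thm:main} is a Lagrangian form of Kauffman's conjecture that a slice knot of genus one has a slice derivative. The smooth conjecture is false, by work of Cochran and Davis \cite{CD}. Breen and Zupan \cite{BZ} have characterized Lagrangian sliceness by the existence of a suitable derivative link on some Seifert surface, of unrestricted genus. In Theorem~\ref{thm:main} the surface is fixed in advance, and this is what allows us to count.

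Our first application is to pretzel knots.

\begin{theorem}\label{thm:pretzel}
For each $k\geq1$ there is a Legendrian knot $\Lambda_k$ with $\tb=-1$ whose knot type is, up to mirror image, the pretzel knot $P(3,-3,2k+1)$, and such that
\begin{itemize}
\item $\Lambda_1$, a maximal representative of $m(9_{46})$, has exactly two Lagrangian fillings;
\item $\Lambda_k$ has exactly one Lagrangian filling for every $k\geq2$.
\end{itemize}
\end{theorem}

The second application comes from tying a knot into one band of the Seifert surface of $\Lambda_1$. The \emph{kernel} of a filling $D$ is the kernel of $\pi_1(S^3\setminus\Lambda)\to\pi_1(\RR^4\setminus D)$. It is unchanged by compactly supported homeomorphisms of $\RR^4$.

\begin{theorem}\label{thm:add}
Let $J$ be a Legendrian knot with $\tb(J)=-1$ whose fillings have pairwise distinct kernels. Then there is a Legendrian knot $\Lambda(J)$ of genus one with $\tb=-1$ whose fillings have pairwise distinct kernels, and
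\[
|\DD(\Lambda(J))|=|\DD(J)|+1.
\]
\end{theorem}

Starting from the unknot and iterating, and using $\Lambda_2$ for $n=1$, we obtain the following.

\begin{corollary}
For every $n\geq1$ there is a Legendrian knot of Seifert genus one with exactly $n$ Lagrangian fillings. No two of these fillings are topologically isotopic relative to the boundary.
\end{corollary}

\begin{remark}
The knots above are specific Legendrian representatives, constructed in Sections~\ref{sec:pretzel} and~\ref{sec:add}. We make no claim about other representatives of the same knot types, or about nonorientable fillings.
\end{remark}

Mixed tori with several splitting slopes were used by Christian--Li \cite{CL} and Etnyre--Roy \cite{ER} to classify fillings of lens spaces. The cable space which appears in Section~\ref{sec:pretzel} is familiar from the work of Baldwin and Sivek \cite{BS} on these pretzel knots. The satellite operation of Theorem~\ref{thm:add} is a Legendrian version of one used by Cochran, Harvey and Leidy \cite{CHL} to study smooth concordance.

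\section{Background}

\subsection{Fillings of contact manifolds}
A \emph{filling} of a closed contact $3$-manifold $M$ will mean a Liouville domain $V$ together with a contactomorphism $M\to\partial V$, called the \emph{marking}. The Liouville flow then embeds the symplectization of $M$ in the completion $\widehat V$. Two fillings are \emph{equivalent} if some symplectomorphism between their completions is the identity of this symplectization outside a compact set. We write $\Fill(M)$ for the set of equivalence classes.

The class of a filling is not changed by a contact isotopy of the marking, or by a Liouville homotopy which fixes the contact structure on the boundary; see \cite[\S11.2]{CE}. The subgroup
\[
K(V)=\ker(\pi_1M\to\pi_1V)
\]
depends only on the class of $V$.

We will use the following theorems of Gromov \cite{Gro} and McDuff; see \cite[\S\S9.4--9.5]{MS}.

\begin{theorem}\label{thm:gromov}
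Let $X$ be a connected exact symplectic $4$-manifold, with a symplectomorphism from the complement of a compact set in $X$ to the complement of a compact star-shaped set in $\RR^4$. Then this map agrees, outside a larger compact set, with a symplectomorphism $X\to\RR^4$. Moreover, every compactly supported symplectomorphism of $\RR^4$ is the end of a compactly supported Hamiltonian isotopy.
\end{theorem}

\subsection{Lagrangian disks and contact surgery}
For any Legendrian knot $\Lambda\subset S^3$, let $M_\Lambda$ denote contact $(+1)$-surgery on $\Lambda$, and let $\Lambda^*\subset M_\Lambda$ be the dual Legendrian knot. Legendrian surgery on $\Lambda^*$ returns $S^3$. The next lemma refines the correspondence of \cite{CET}.

\begin{lemma}\label{lem:dict}
There is a bijection $\Fill(M_\Lambda)\to\DD(\Lambda)$. If $V$ corresponds to $D$, then $\widehat V\cong\RR^4\setminus D$, and the kernel of $D$ is the preimage of $K(V)$ under the surjection $\pi_1(S^3\setminus\Lambda)\to\pi_1M_\Lambda$.
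\end{lemma}

\begin{proof}
We use the Weinstein handle model. For $q,p\in\RR^2$ let $\lambda_0=2p\cdot dq+q\cdot dp$, with Liouville field $2p\,\partial_p-q\,\partial_q$. Put
\[
\Pi=\{q=0\},\qquad H=\{|q|^2|p|<\epsilon\}.
\]
The set $H$ is invariant under the flow. Its subset $H\setminus\{p=0\}$ is the symplectization of a neighborhood of the Legendrian circle $\{|p|=1,q=0\}$. We fix an identification of this neighborhood with a neighborhood of $\Lambda$. Likewise $H\setminus\Pi$ is the symplectization of a neighborhood of $\Lambda^*=\{|q|=1,p=0\}$. The flow identifies the two neighborhoods away from the two circles, and $M_\Lambda$ is obtained by gluing the second of them to $S^3\setminus\Lambda$. None of what follows is affected by shrinking $\epsilon$.

Given a filling $V$, glue $H$ to $\widehat V$ along $H\setminus\Pi$. The result $X=\widehat V\cup\Pi$ is the completion of $V$ with a $2$-handle attached along $\Lambda^*$. It is exact, and its end is identified with the end of $\RR^4$. By Theorem~\ref{thm:gromov} we obtain a symplectomorphism $X\to\RR^4$, and the image of $\Pi$ is a well-defined element of $\DD(\Lambda)$. An equivalence $\widehat V\to\widehat V'$ is the identity near $\Pi$, so it extends to $X\to X'$. This defines the map, and the second sentence of the lemma is immediate.

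To prove surjectivity, let $D$ be a disk filling $\Lambda$. By the Lagrangian neighborhood theorem, the identification fixed at infinity extends to a symplectic embedding $\Phi$ of a neighborhood of $\Pi$ which takes $\Pi$ to $D$. We may take this neighborhood to be simply connected, so $\Phi^*\lambda_{\mathrm{std}}-\lambda_0=dg$ with $g$ vanishing at infinity. After changing $\lambda_{\mathrm{std}}$ by the differential of a compactly supported function, $\Phi$ therefore preserves Liouville forms on $H\cap\{|q|<r\}$, for small $r$ and $\epsilon$. This set is invariant under the forward flow, so the backward flow extends $\Phi$ to an embedding of $H$. Then $\RR^4\setminus D$ is the completion of a filling of $M_\Lambda$, and gluing $H$ to it returns $(\RR^4,D)$.

To prove injectivity, suppose that $V$ and $V'$ give isotopic disks. Then there is a symplectomorphism $\phi\colon X\to X'$ which preserves $\Pi$ and is the identity at infinity. By Smale's theorem, $\phi|_\Pi$ is isotopic to the identity through compactly supported diffeomorphisms. Cutting off the cotangent lift of this isotopy, we may arrange that $\phi|_\Pi=\mathrm{id}$. By the uniqueness of Lagrangian neighborhoods we may then arrange that $\phi=\mathrm{id}$ near $\Pi$. Now $\phi$ restricts to an equivalence $\widehat V\to\widehat V'$.
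\end{proof}

\subsection{Basic slices and rotation numbers}\label{sec:rot}
We use the theory of convex tori from \cite{Hon}; see also \cite{EH}. Let $S$ be a convex torus in a region where the contact structure is trivialized. There is a class $\rho_S\in H^1(S;\ZZ)$ whose value on a primitive homology class is the rotation number of a Legendrian curve in that class which meets the dividing set minimally.

Consider a basic slice whose boundary dividing curves represent $v$ and $w$, oriented so that the intermediate slopes are positive combinations of $v$ and $w$. Across the slice, $\rho$ changes by $\pm\mathrm{PD}(w-v)$. This is the relative Euler class, and its sign is the sign of the slice. A tight, minimally twisting union of two basic slices is virtually overtwisted exactly when the signs differ. Evaluating on the dividing class of the middle torus gives the following test.

\smallskip
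\noindent$(*)$ \emph{Let $T$ separate two basic slices whose union is tight and minimally twisting, and let $\delta$ be the class of an oriented dividing curve of $T$. Then $T$ is mixed if and only if $\rho(\delta)$ changes by the same amount on moving away from $T$ across either slice.}
\smallskip

Only differences occur here, so the two slices may be trivialized separately.

\subsection{Splitting along a mixed torus}\label{sec:split}
Let $T\subset M$ be mixed. Choose coordinates in which $T$ has dividing slope $\infty$ and the far sides of its basic slices have slopes $-1$ and $s_2$. The \emph{splitting slopes} are the integers $0\leq s\leq s_2-1$. In other words, if $\delta$ is the dividing class, they are the slopes which meet $\delta$ once and lie strictly between the two outer slopes, on the side not containing $\delta$.

For a splitting slope $s$, let $M_s$ be obtained by cutting $M$ along $T$ and gluing in two tight solid tori with meridian $s$. These are standard neighborhoods of Legendrian knots, which we call the \emph{cores}. Attaching a round symplectic $1$-handle \cite{Avd} along the cores turns a filling of $M_s$ into a filling of $M$. This gives a map
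\[
r_s\colon\Fill(M_s)\to\Fill(M).
\]

\begin{theorem}[{Christian--Menke \cite[Theorem 1.1]{CM}}]\label{thm:CM}
Let $T$ be a mixed torus in a closed contact $3$-manifold $M$, and let $V$ be an exact filling of $M$. Then there are a splitting slope $s$ and an exact filling $V'$ of $M_s$ such that, up to Liouville homotopy, $V$ is obtained from $V'$ by attaching a round symplectic $1$-handle along the cores.
\end{theorem}

In \cite{CM} the domain $V'$ is produced by cutting $V$ along a solid torus whose boundary is isotopic to $T$ through convex tori. Thus the resulting identification of boundaries is, up to contact isotopy, the identity outside an invariant neighborhood of $T$. We use the theorem in this form.

\begin{corollary}\label{cor:CM}
The images of the maps $r_s$ cover $\Fill(M)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:CM}, any filling $V$ is equivalent to some $r_s(V')$ with its marking changed by a contactomorphism $\psi$ supported in an invariant neighborhood of $T$. Conjugating by the flow of a contact vector field transverse to $T$, we may isotope $\psi$ so that it is supported in a parallel collar, disjoint from the region changed by the round handle. Then $\psi$ is also a contactomorphism of $M_s$, supported away from the two solid tori. Changing the marking of $V'$ by $\psi$ gives a filling $V''$ with $r_s(V'')=V$.
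\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Throughout this section $\Lambda$ has a mixed Seifert surface $F$, with mixed torus $T\subset M=M_\Lambda$. Since $T$ is nonseparating, each $M_s$ is connected. We write $Z$ for $S^1\times S^2$ with its tight contact structure. Our first task is to identify the split manifolds.

\begin{lemma}\label{lem:identify}
Let $s$ be a splitting slope and let $\gamma=\gamma_s$. Then $M_s$ is diffeomorphic to $M_\gamma$. If either of them has a filling, then they are contactomorphic.
\end{lemma}

\begin{proof}
Let $Y$ be obtained from $S^3$ by contact $(+1)$-surgery on both $\Lambda$ and $\gamma$. We describe $Y$ in two ways.

First regard $Y$ as surgery on $\gamma\subset M$. An invariant neighborhood $N$ of $T$, together with the curve $\gamma$, is modeled on a collar of the boundary of a standard neighborhood of a Legendrian knot in $S^3$, together with a Legendrian meridian. In the model $\gamma$ is a standard unknot, so $(+1)$-surgery on it is tight. Hence the surgered copy of $N$ is tight. Smoothly it is the connected sum of two solid tori with meridian $\gamma$. By \cite{Col} and the uniqueness of the tight solid torus with longitudinal dividing curves \cite{Hon}, it is the contact connected sum of the two solid tori used to define $M_s$. It follows that
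\[
Y\cong M_s\mathbin{\#}Z
\]
as contact manifolds.

Next regard $Y$ as surgery on $\Lambda\subset M_\gamma$. The surgery on $\gamma$ has the framing induced by $F$, so it compresses $F$ to a disk. Thus $\Lambda$ is an unknot with $\tb=-1$ in $M_\gamma$, and $Y$ is diffeomorphic to $M_\gamma\mathbin{\#}(S^1\times S^2)$. The first claim follows from the uniqueness of prime decompositions.

If $M_s$ has a filling, then so does $Y$, and so does $M_\gamma$, which is Legendrian surgery on $\Lambda^*\subset Y$. Under either hypothesis, then, $M_\gamma$ is tight. By \cite{EF} the unknot $\Lambda\subset M_\gamma$ is standard, so $Y\cong M_\gamma\mathbin{\#}Z$ as contact manifolds. This manifold is tight, and the uniqueness of prime decompositions of tight contact manifolds \cite{DG07} gives $M_s\cong M_\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:identify}, the sets $\Fill(M_s)$ and $\Fill(M_{\gamma_s})$ are either both empty or identified by a contactomorphism. Together with Lemma~\ref{lem:dict} and Corollary~\ref{cor:CM}, this gives a surjection
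\[
\bigsqcup_s\DD(\gamma_s)\;\cong\;\bigsqcup_s\Fill(M_s)\longrightarrow\Fill(M)\;\cong\;\DD(\Lambda).\qedhere
\]
\end{proof}

For the applications we also need to know when the resulting fillings are distinct.

\begin{lemma}\label{lem:distinct}
Suppose that, for each splitting slope $s$ with $\Fill(M_s)\neq\emptyset$, both cores have infinite order in $H_1(M_s)$. If $V=r_s(V')$, then $K(V)$ determines both $s$ and $K(V')$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:dict} and~\ref{lem:identify}, $V'$ is the exterior of a slice disk for $\gamma_s$, so $H_1(M_s)\to H_1(V')$ is an isomorphism. Hence the cores have infinite order in $\pi_1V'$. Up to homotopy, $V$ is obtained from $V'$ by attaching an annulus along the cores. So $\pi_1V$ is an HNN extension of $\pi_1V'$ along infinite cyclic subgroups, and $\pi_1V'\to\pi_1V$ is injective.

The dividing class $\delta$ of $T$ is homotopic to a core, so it has infinite order in $\pi_1V$, whereas $\gamma_s$ is nullhomotopic. These two classes form a basis of $\pi_1T$. Thus the kernel of $\pi_1T\to\pi_1V$ is generated by $\gamma_s$, which determines $s$.

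By injectivity, the maps from $\pi_1(M\setminus T)$ to $\pi_1V$ and to $\pi_1V'$ have the same kernel. The image of this kernel under the surjection $\pi_1(M\setminus T)\to\pi_1M_s$ is $K(V')$.
\end{proof}

\section{Proof of Theorem~\ref{thm:pretzel}}\label{sec:pretzel}

We first construct the knots $\Lambda_k$, then find their mixed tori and count their fillings, and finally determine their knot types. Fix $k\geq1$.

We work with fronts in $J^1(S^1)$, regarded as a standard neighborhood of a Legendrian $S^1\times\{\mathrm{pt}\}$ in $Z=\partial(S^1\times B^3)$. Framings, linking numbers and rotation numbers are computed from these fronts. Say that a horizontal strand, oriented to the right, \emph{descends past $j$ strands} if it turns back at a right cusp, runs down and to the left across the $j$ strands directly beneath it, and resumes its course at a left cusp. Descending past no strands is a positive stabilization.

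Begin with three horizontal strands. Let the top strand descend past two strands, and then let the new top strand descend past one. Smoothly, the result is the closure of the negative half twist on three strands. The middle strand closes up to a knot $L_0$ and the outer strands close up to a knot $L$. These are the core and the boundary of a M\"obius band. From the front,
\[
\tb(L_0)=-1,\quad\rot(L_0)=1,\quad\tb(L)=-2,\quad\rot(L)=1,\quad\operatorname{lk}(L_0,L)=-1.
\]
The knot $L$ is a $(2,-1)$-cable of $L_0$. It lies on a torus $S$ around $L_0$ which induces on it the framing $-2$.

Between the two descents, stabilize the bottom strand positively $k$ times. This replaces $L$ by $L_1=S_+^k(L)$. Place the right cusp of the last zigzag opposite the left cusp of $L_0$, and join the two by a horizontal arc $a$, as in Figure~\ref{fig:front}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.95]
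\draw[thick] (0,3)--(1.6,3) to[out=180,in=0] (0.6,1)--(3,1)
  to[out=180,in=0] (2.2,0.2)--(5.5,0.2) to[out=0,in=180] (8,1.8);
\draw[thick] (0,1.8)--(5.5,1.8) to[out=0,in=180] (8,3);
\draw[thick,blue] (0,2.4)--(5,2.4) to[out=180,in=0] (4,1)--(5.5,1)
  to[out=0,in=180] (8,2.4);
\draw[dashed,red] (3,1)--(4,1);
\node[above,red] at (3.5,1) {$a$};
\node[left] at (0,3) {$L_1$};
\node[left,blue] at (0,2.4) {$L_0$};
\node[left] at (0,1.8) {$L_1$};
\end{tikzpicture}
\caption{The link $L_0\cup L_1\subset J^1(S^1)$ and the arc $a$, for $k=1$. The left and right ends are identified.}
\label{fig:front}
\end{figure}

Replacing the two cusps by two parallel strands along $a$ gives a Legendrian knot $K$, a band sum of $L_1$ and $-L_0$. The band joins adjacent strands and creates no crossings, so smoothly it lies in the M\"obius band. Thus $K$ is an embedded curve on a M\"obius band which winds once around it, and is therefore isotopic to the core. A Weinstein $2$-handle attached along $K$ smoothly cancels the $1$-handle of $S^1\times B^3$. Hence Legendrian surgery on $K$ yields a fillable $S^3$, which is $(S^3,\xi_{\mathrm{std}})$.

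We define $\Lambda=\Lambda_k\subset S^3$ to be the image of a small standard Legendrian unknot encircling the band of $K$.

Let $T=\partial N(L_0)$ be the boundary of a standard neighborhood which meets $a$ once, and take the band to be much thinner than this neighborhood. Remove from $T$ a small disk around $T\cap a$, and attach a tube which follows $a$ and ends on $\Lambda$. The result $F$ is disjoint from $K$, so it is a genus one Seifert surface for $\Lambda$ in $S^3$. It induces the same framing on $\Lambda$ as the small spanning disk does, so $\tb(\Lambda)=-1$.

We next describe $M=M_\Lambda$. Contact $(+1)$-surgery on a standard unknot amounts to attaching a Weinstein $1$-handle, with the strands through the unknot running over the handle \cite{DG09}. So $M$ is obtained from $Z$ by attaching a $1$-handle at the ends of $a$, and then a $2$-handle along the connected sum of $L_1$ and $-L_0$ formed over it. These two handles make up a round $1$-handle attached along $L_0$ and $L_1$; see \cite{Avd} and \cite[\S2.8]{CM}. In particular $M$ is fillable. As a contact manifold it is
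\[
M=\bigl(Z\setminus(N(L_0)\cup N(L_1))\bigr)\big/\,\partial N(L_0)\sim\partial N(L_1),
\]
where the gluing matches the oriented contact longitudes and reverses the meridians. This description agrees with the surgery description outside a thin neighborhood of $L_0\cup L_1\cup a$. The dual knot $\Lambda^*$ runs once across the round handle and returns along $a$. We continue to write $T$ for the glued torus, which is nonseparating.

Let $m_0,m_1$ be the meridians of $L_0,L_1$, let $\ell$ be the product longitude of $L_0$, and let $h_i$ be the class on $\partial N(L_i)$ which is parallel to $L$ in $S$. Thus $h_0=2\ell-m_0$, and $h_1$ is the cabling longitude of $L_1$. Define classes on $T$ as follows, the two columns being identified by the gluing.
\begin{equation}\label{eq:classes}
\begin{array}{c|c|c}
&\text{on }\partial N(L_0)&\text{on }\partial N(L_1)\\\hline
\delta&\ell-m_0=h_0-\ell&h_1-km_1\\
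\alpha&-m_0=h_0-2\ell&m_1\\
\beta=\delta-\alpha&\ell&h_1-(k+1)m_1
\end{array}
\end{equation}
Here $\delta$ is the dividing class.

\begin{lemma}\label{lem:mixed}
The torus $T$ is mixed, and its splitting slopes are $\alpha$ and $\beta$.
\end{lemma}

\begin{proof}
On the side of $L_1$ we take the basic slice
\[
B_1=N(S_+^{k-1}(L))\setminus N(L_1),
\]
inside a small neighborhood of $L$. Its far boundary has dividing class $\delta+\alpha$. On both of its boundary tori $\rho(m_1)=0$. So on moving away from $T$, the value $\rho(\delta)$ changes from $\rot(L_1)$ to $\rot(S_+^{k-1}(L))=\rot(L_1)-1$.

On the side of $L_0$, the contact framing of $L$ equals the framing induced by $S$. We may therefore make $S$ convex while fixing $L$, and its dividing curves are then parallel to $L$. The layer between $T$ and $S$ is minimally twisting, since otherwise the solid torus bounded by $S$ would be overtwisted. The classes $\delta$ and $h_0=2\delta-\alpha$ form a basis. So this layer contains a basic slice $B_0$, adjacent to $T$ and disjoint from a neighborhood of $L$, whose far boundary has dividing class $h_0$; the rest of the layer is nonrotative \cite{Hon}.

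On the far boundary of $B_0$ we thus have $\rho(h_0)=\rot(L)=1$. On $T$ we have $\rho(h_0)=2\rot(L_0)=2$. The change in $\rho$ across $B_0$ is $\pm\mathrm{PD}(h_0-\delta)$, which takes the same value on $h_0$ and on $\delta$. Hence $\rho(\delta)$ changes by $-1$ on this side also.

The union $B_0\cup B_1$ is tight because $M$ is fillable, and it is minimally twisting because its slopes are positive combinations of $\delta+\alpha$ and $2\delta-\alpha$. By $(*)$, the torus $T$ is mixed.

Finally, the slopes meeting $\delta$ once are the classes $\pm(\alpha+j\delta)$. The two outer slopes are those with $j=1$ and $j=-2$. The splitting slopes are therefore given by $j=0$ and $j=-1$, and these are $\alpha$ and $\beta$.
\end{proof}

By Legendrian realization we may assume that $T$ contains Legendrian curves $\gamma_\alpha$ and $\gamma_\beta$ of these slopes, each meeting the dividing set twice and missing a small disk around $T\cap a$. Thus $F$ is a mixed Seifert surface.

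\begin{lemma}\label{lem:curves}
The curve $\gamma_\alpha$ is an unknot with $\tb=-1$. The same is true of $\gamma_\beta$ if $k=1$, while $\tb(\gamma_\beta)\neq-1$ if $k\geq2$. The hypothesis of Lemma~\ref{lem:distinct} is satisfied.
\end{lemma}

\begin{proof}
By construction $M_\alpha=Z$. Its cores $L_0$ and $L_1$ represent once and twice a generator of $H_1(Z)$.

To compute $M_\beta$, let $c$ be the core of the solid torus in $Z$ which lies outside $S$. The complement of $N(L_0)\cup N(L_1)$ in $Z$ is a cable space. It is Seifert fibered over an annulus, with regular fibers $h_0,h_1$ on its boundary and with $c$ as its only exceptional fiber. Its first homology is free on $c$ and $m_1$, and
\begin{equation}\label{eq:homology}
h_0=h_1=2c,\qquad\ell=c-m_1,\qquad m_0=-2m_1.
\end{equation}
The slope $\beta$ meets $h_0$ once and meets $h_1$ in $k+1$ points. So $M_\beta$ is Seifert fibered over the sphere with two exceptional fibers, and is a union of two solid tori. By \eqref{eq:classes} and \eqref{eq:homology},
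\[
H_1(M_\beta)=\langle c,m_1\mid c=m_1,\ 2c=(k+1)m_1\rangle\cong\ZZ/(k-1).
\]
If $k=1$, it follows that $M_\beta$ is diffeomorphic to $S^1\times S^2$. Its cores are the two copies of $\delta$, which represent $2c$ and $c$.

By Lemma~\ref{lem:identify}, $M_s$ is smoothly the result of $(\tb(\gamma_s)+1)$-surgery on $\gamma_s$. When this is $S^1\times S^2$, Gabai's Property R theorem \cite{Gab} shows that $\gamma_s$ is an unknot with $\tb=-1$. When $k\geq2$ the group $H_1(M_\beta)$ is finite, so $\tb(\gamma_\beta)\neq-1$, and $\Fill(M_\beta)$ is empty by Lemmas~\ref{lem:dict} and~\ref{lem:identify}.
\end{proof}

An unknot with $\tb=-1$ is standard \cite{EF}, and so has exactly one filling \cite{EP}. Theorem~\ref{thm:main} and Lemma~\ref{lem:curves} now show that $\Lambda_k$ has exactly one filling for $k\geq2$, and that $\Lambda_1$ has at most two. The two fillings of $\Lambda_1$ arise from different slopes, so they have different kernels by Lemma~\ref{lem:distinct}. It remains to name the knots.

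\begin{lemma}\label{lem:type}
Up to mirror image, $\Lambda_k$ is the pretzel knot $P(3,-3,2k+1)$.
\end{lemma}

\begin{proof}
We show that both knot groups have the presentation
\begin{equation}\label{eq:group}
\bigl\langle c,d,t\ \big|\ t\,d\,t^{-1}=c^2e^{-2},\quad t\,d^{-k-1}c^2\,t^{-1}=e\bigr\rangle,
\qquad e=d^{-1}c.
\end{equation}

Cutting the exterior of $\Lambda_k$ along $F$ gives $X=Z\setminus N(L_0\cup L_1\cup a)$. Let $F_i\subset\partial X$ be the copy of $F$ coming from $\partial N(L_i)$. Since $a$ is a radial arc from $L_0$ to $S$, the part of $X$ inside $S$ is $F_0\times[0,1]$. The part outside $S$ is a solid torus with core $c$. The two parts meet in the annulus $A=S\setminus N(L_1)$, whose core is $h_0$ on one side and $c^2$ on the other.

Choose a basis $h_0,e$ of $\pi_1F_0$, based on an edge of $A$, with $e$ in the homology class $\ell$. By van Kampen's theorem $\pi_1X$ is free on $c$ and $e$, and $\pi_1F_0=\langle c^2,e\rangle$.

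The group $\pi_1F_1$ is generated by $c^2$ and a meridian of $L_1$. This meridian passes inside $L_1$ from one edge of $A$ to the other, and returns on the outside. Inserting an arc across $A$ and its reverse, we write it as a product of two loops. The first is a curve on $F_0$ which meets $h_0$ once, so it is $e^{\pm1}$ up to powers of $c^2$ on either side. The second is a curve on the boundary of the outer solid torus which meets the core of $A$ once, so it is an odd power of $c$. It follows that $\pi_1F_1$ is conjugate to $\langle c^2,d\rangle$, where $d=ce^{-1}$. By \eqref{eq:homology}, the homology class of $d$ is $m_1$.

The knot group is the HNN extension of $\pi_1X$ given by the gluing isomorphism $\pi_1F_1\to\pi_1F_0$. By \eqref{eq:classes}, this isomorphism acts on homology by
\[
m_1\mapsto h_0-2\ell,\qquad h_1-(k+1)m_1\mapsto\ell.
\]
By Nielsen's theorem, an isomorphism between free groups of rank two is determined up to an inner automorphism by its action on homology. An inner automorphism can be absorbed into the stable letter $t$. This gives \eqref{eq:group}.

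Now consider $P(2p_1+1,2p_2+1,2p_3+1)$, with its Seifert surface made of two disks and three twisted bands. The complement of this surface retracts to a theta graph. Its edges $a_1,a_2,a_3$ run from the front of the diagram to the back, with band $i$ lying between $a_i$ and $a_{i+1}$. Put $x_i=a_ia_{i+1}^{-1}$, so that $x_1x_2x_3=1$. A path along band $i$ pushes off to $x_i^{p_i}a_i$ on one side of the surface, and to $a_{i+1}^{-1}x_i^{p_i}$ on the other. Apply this to the loops through bands $1,2$ and through bands $2,3$, and write $x,y,z$ for $x_1,x_2,x_3$. The knot group is then generated by $x,y,z,t$, with relations $xyz=1$ and
\[
t\,x^{p_1}y^{-p_2-1}\,t^{-1}=x^{p_1+1}y^{-p_2},\qquad
t\,y^{p_2+1}z^{-p_3}x\,t^{-1}=y^{p_2+1}z^{-p_3}.
\]
Take $(p_1,p_2,p_3)=(1,-2,k)$, and set $d=xy=z^{-1}$ and $c=d^{k+1}y^{-1}$. Then $y=c^{-1}d^{k+1}$ and $x=d^{-k}c$, and the two relations become
\[
t\,d\,t^{-1}=d^{-k}(c^2e^{-2})d^k,\qquad t\,d^{-k-1}c^2\,t^{-1}=d^{-k}e\,d^k.
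\]
Replacing $t$ by $d^kt$ gives \eqref{eq:group}.

The pretzel knot has genus one and is therefore prime. A prime knot is determined up to mirror image by its group \cite{Whi,GL}.
\end{proof}

The knot $P(3,-3,3)$ is $9_{46}$ up to mirror image, and $m(9_{46})$ is the chirality which admits $\tb=-1$. This value is maximal because the knot is slice. This completes the proof of Theorem~\ref{thm:pretzel}.\qed

\section{Proof of Theorem~\ref{thm:add}}\label{sec:add}

We keep the notation of Section~\ref{sec:pretzel}, with $k=1$. Let $\eta$ be a Legendrian copy of $\gamma_\beta$, pushed slightly off $T$ into the side containing $B_0$. It is disjoint from $F$, and by Lemma~\ref{lem:curves} it is an unknot with $\tb=-1$ in $S^3$.

The exterior $E(\eta)=S^3\setminus N(\eta)$ is a tight solid torus with longitudinal dividing curves. Since $\tb(J)=-1$, we may identify it with a standard neighborhood of $J$ in such a way that the meridian of $\eta$ goes to the Seifert longitude of $J$. We let $\Lambda(J)$ be the image of $\Lambda_1$. Equivalently, we remove $N(\eta)$ from $S^3$ and glue in the exterior $E(J)$, exchanging meridians and longitudes.

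The surface $F$ is a Seifert surface for $\Lambda(J)$, so $\tb(\Lambda(J))=-1$. Its Seifert form is unchanged, so the Alexander polynomial is still $(2t-1)(t-2)$ and the genus is exactly one.

\begin{lemma}
The surface $F$ is a mixed Seifert surface for $\Lambda(J)$, with splitting slopes $\alpha$ and $\beta$.
\end{lemma}

\begin{proof}
It suffices to move $B_0$ off $\eta$ by a contact isotopy of $M$ which fixes a neighborhood of $T\cup B_1$. The slope $\beta$ meets both $\delta$ and $h_0$ once. Join $\eta$ to a ruling curve of slope $\beta$ on the far boundary of $B_0$ by a convex annulus. Its dividing set has two endpoints on each boundary component.

A boundary-parallel dividing arc would give a bypass, and hence a convex torus of slope $\beta$ inside $B_0$. This is impossible, because $\beta=h_0-\delta$ is not a positive combination of $\delta$ and $h_0$. So both arcs cross the annulus, and $\eta$ is Legendrian isotopic across it to the far boundary of $B_0$, and then slightly beyond. Extend this to a contact isotopy supported away from $T\cup B_1$. The preimage of $B_0$ is the required basic slice.
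\end{proof}

The split manifolds $M_\alpha(J)$ and $M_\beta(J)$ of $M_{\Lambda(J)}$ are obtained from $M_\alpha$ and $M_\beta$ by replacing $N(\eta)$ with $E(J)$. This replacement does not change first homology, so the cores still have infinite order, and Lemma~\ref{lem:distinct} applies.

In $M_\alpha=Z$ the knot $\eta$ is parallel to $L_0$. So $Z\setminus N(\eta)$ is a tight solid torus whose meridian is the meridian of $\eta$, and whose dividing curves meet this meridian once. It is glued to $E(J)$ with its meridian along the Seifert longitude of $J$, which has slope $\tb(J)+1$. Therefore
\[
M_\alpha(J)\cong M_J
\]
as contact manifolds. By Lemma~\ref{lem:dict}, this manifold has $|\DD(J)|$ fillings, and by hypothesis the subgroups $K(V')$ of these fillings are pairwise distinct.

In $M_\beta$ the knot $\eta$ bounds a meridian disk of one of the two solid tori. This disk induces the framing given by $T$, which is the Seifert framing of $\eta$ in $S^3$. Hence, smoothly,
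\[
M_\beta(J)\cong M_\beta\mathbin{\#}\bigl(E(\eta)\cup E(J)\bigr)=M_\beta\mathbin{\#}S^3\cong S^1\times S^2.
\]
As in Lemma~\ref{lem:curves}, it follows that $\gamma_\beta$ is still an unknot with $\tb=-1$. By Lemmas~\ref{lem:dict} and~\ref{lem:identify} and \cite{EP}, the manifold $M_\beta(J)$ has exactly one filling.

Corollary~\ref{cor:CM} now shows that every filling of $M_{\Lambda(J)}$ is obtained by attaching a round handle to one of these $|\DD(J)|+1$ fillings. By Lemma~\ref{lem:distinct}, the resulting fillings $V$ have pairwise distinct subgroups $K(V)$. Lemma~\ref{lem:dict} translates these two statements into Theorem~\ref{thm:add}.\qed

\end{document}
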